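# The conjugacy problem for all countable groups reduces to orbit equivalence and von Neumann equivalence over every nonamenable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be any countable nonamenable group. We construct a Borel map from all probability-measure-preserving (pmp) actions of $\mathbb F_\infty$ to free mixing actions of Γ. It sends conjugate actions to conjugate actions, and non-conjugate actions to actions whose II₁ factors are not stably isomorphic. This determines the complexity of conjugacy for every nonamenable group up to Borel bireducibility. For orbit equivalence and von Neumann equivalence it gives the best lower bound that is valid for all nonamenable groups.

## 1. Introduction

Free ergodic pmp actions $\Gamma\curvearrowright Y$ are usually compared by five relations: conjugacy, orbit equivalence, stable orbit equivalence, von Neumann equivalence, and stable von Neumann equivalence. Conjugacy is the finest. The last is the coarsest: it means that the factors $L^\infty(Y)\rtimes\Gamma$ have isomorphic nonzero corners. All five relations are analytic.

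### Previous results

Conjugacy of ergodic actions is complete analytic for $\mathbb Z$ [FRW] and for groups that surject onto $\mathbb Z$ [FW]. Törnquist [Tö] proved that conjugacy and orbit equivalence are not Borel for a class of groups with relative property (T). Epstein and Törnquist [ET] showed, for many groups containing $\mathbb F_2$, that conjugacy is complete analytic and that orbit and von Neumann equivalence are not Borel.

For an *arbitrary* nonamenable group, the best results I know are the following.

* Building on Ioana [I2] and Epstein [Ep], it is shown in [IKT] that $E_0$ reduces to orbit equivalence of free mixing actions, and that this relation is not classifiable by countable structures.
* Gardella and Lupini [GL] proved that the five relations are not Borel on free weakly mixing actions. They construct a *countable-to-one Borel homomorphism* from isomorphism of countable abelian groups. They also treat extensions of equivalence relations and unimodular locally compact groups.

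### New results

Let $\mathcal A$ be the Polish space of all pmp actions of $\mathbb F_\infty=\langle e_1,e_2,\dots\rangle$ on $Z=[0,1]$, and let $\mathsf C$ be conjugacy on $\mathcal A$. Every countable group is a quotient of $\mathbb F_\infty$, so conjugacy of actions of any countable group is Borel reducible to $\mathsf C$.

**Theorem A.** *Let Γ be a countable nonamenable group. There is a Borel map $a\mapsto\sigma_a$ from $\mathcal A$ to the free mixing pmp actions of Γ such that the following are equivalent:*

1. *$a$ and $b$ are conjugate;*
2. *$\sigma_a$ and $\sigma_b$ are conjugate;*
3. *$\sigma_a$ and $\sigma_b$ are stably von Neumann equivalent.*

**Theorem B.** *Let $R$ be an ergodic nonamenable countable pmp equivalence relation. There is a Borel map $a\mapsto R_a$ from $\mathcal A$ to the ergodic class-bijective pmp extensions of $R$ with the following properties. If $a,b$ are conjugate, then $R_a,R_b$ are isomorphic over $R$. If $L(R_a),L(R_b)$ are stably isomorphic, then $a,b$ are conjugate.*

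**Corollary C.** *Let Γ be a countable nonamenable group, and consider its free mixing, free weakly mixing, or free ergodic actions.*

1. *Conjugacy is Borel bireducible with $\mathsf C$. In particular, its complexity does not depend on Γ.*
2. *$\mathsf C$ is Borel reducible to each of the five relations. So are isomorphism of ergodic transformations and isomorphism of countable graphs. All five relations are complete analytic.*
3. *The bound $\mathsf C$ is optimal: there is a nonamenable Γ for which all five relations are bireducible with $\mathsf C$.*
4. *$\mathsf C$ also reduces to the five relations on the free ergodic pmp actions of any nonamenable unimodular locally compact second countable group.*

Compared with [GL], the countable-to-one homomorphism becomes a reduction, abelian groups are replaced by the universal conjugacy relation, and weak mixing becomes mixing.

### Method

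We encode $a$ in a cocycle superrigid action $\mathrm{SL}_3(\mathbb Z)\curvearrowright D_a$. We then percolate the Gaboriau–Lyons forest and attach an independent point of $D_a$ to each cluster. The clusters are large enough to be nonamenable, but small enough to form an almost malnormal subrelation. A spectral gap argument recovers the clusters and $D_a$ from the II₁ factor.

Letting a free group act through a property (T) group is an idea of [ET, GL]. We also use Epstein's coinduction [Ep], a variant of Ioana's tensor-length deformation [I1], Popa's spectral gap principle [P3] in the spirit of Chifan–Ioana [CI], and a separability argument as in [GP, I2].

## 2. Conventions and quoted results

Equivalence relations on probability spaces are countable and pmp, and null sets are ignored. *Extension* means class-bijective pmp extension. Subsets, subrelations, cocycles and elements of the full group lift to any extension, and we denote the lifts by the same letters.

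A relation $S$ is *nowhere amenable* if no restriction to a non-null set is hyperfinite. Equivalently, $L(S)$ has no amenable direct summand. Restrictions of aperiodic relations to non-null sets are aperiodic. We view elements of $L(S)$ as kernels in $L^2(S)$.

Throughout, $G=\mathrm{SL}_3(\mathbb Z)$ and $\iota(g)=(g^{\mathsf T})^{-1}$.

**(Q1)** [GaL; BHI, Theorem A]. The orbit relation of $\Gamma\curvearrowright[0,1]^\Gamma$, for Γ nonamenable, contains the orbits of a free ergodic action of $\mathbb F_2$. So does the Bernoulli extension with base $[0,1]$ of any ergodic nonamenable relation.

**(Q2)** [Dr, Theorem A]. Consider an action of a property (T) group that is coinduced from a subgroup of infinite index. Every cocycle of this action into a countable group is cohomologous to a homomorphism.

**(Q3)** [Ma, Pr, HR]. The group $G$ has trivial centre. Every endomorphism of $G$ with infinite image is an automorphism. The group $\mathrm{Out}(G)$ has order two and is generated by $\iota$.

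**(Q4)** [P2, §2]. Let $P,Q$ be subalgebras of a tracial von Neumann algebra $M$. Write $P\prec_MQ$ if there are projections $p_0\in P$ and $q\in Q$, a normal unital $*$-homomorphism $\phi:p_0Pp_0\to qQq$, and a nonzero partial isometry $v\in p_0Mq$ with $wv=v\phi(w)$ for all $w$. This fails exactly when there are unitaries $u_n\in P$ with $\|\mathbb E_Q(mu_nm')\|_2\to0$ for all $m,m'\in M$.

If $A,B$ are Cartan subalgebras of a II₁ factor and $A\prec B$, they are unitarily conjugate [P1, Theorem A.1]. The associated equivalence relations are then isomorphic [FM].

**(Q5)** [PV, Theorem 1.6]. Let $N=A\rtimes\mathbb F_2$ be a tracial crossed product with $A$ abelian. If $B\subset qNq$ is abelian and its normalizer generates a nonamenable algebra, then $B\prec_NA$.

**(Q6)** [P3; I3, Lemma 2.3]. Let $T$ be a tracial von Neumann algebra with no amenable direct summand. Let $\xi_n$ be vectors in a $T$-bimodule that is weakly contained in the coarse bimodule. If $\|w\xi_n\|\le\|w\|_2$ and $\|w\xi_n-\xi_nw\|\to0$ for all $w\in T$, then $\|\xi_n\|\to0$.

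**Coinduction.** Let $\mathcal E\subset\mathcal R$ be relations on $\mathcal X$ such that every $\mathcal R$-class contains infinitely many $\mathcal E$-classes. Let $c$ be a cocycle from $\mathcal E$ to a countable group with a pmp action on a space $V$. The *coinduced extension* $\mathcal Y$ consists of the pairs $(x,\eta)$, where $\eta:[x]_{\mathcal R}\to V$ satisfies
$$\eta(z')=c(z',z)\eta(z)\qquad\text{for }(z',z)\in\mathcal E .$$
Given $x$, the values of η at representatives of the $\mathcal E$-classes are independent, each with the law of $V$. The relation $\mathcal R_{\mathcal Y}$ moves the root $x$ and keeps η.

A measurable enumeration of representatives identifies $\mathcal Y$ with the product space $\mathcal X\times V^{\mathbb N}$. When $\mathcal E$ is equality, $\mathcal Y$ is the Bernoulli extension with base $V$.

## 3. Encoding in actions of $\mathrm{SL}_3(\mathbb Z)$

Let $T_1,T_2$ be the automorphisms of $\mathbb T^2$ given by the two elementary generators of $\mathrm{SL}_2(\mathbb Z)$. Let $T_3$ be translation by a point $\zeta\in\mathbb T^2$. This point is arbitrary until §7.

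**Lemma 3.1.** *There are an atomless standard probability space $(D,\rho)$, a map $j:D\to\mathbb T^2$, elements $g_1,g_2,g_3\in G$, a subgroup $G_0\le G$, and pmp actions $D_a$ of $G$ on $D$, depending continuously on $a\in\mathcal A$, such that:*

1. *$D_a$ is free and weakly mixing, and every cocycle of $D_a$ into $G$ is cohomologous to a homomorphism;*
2. *$D_a$ and $D_b$ are conjugate if and only if $a$ and $b$ are;*
3. *$G_0$ is not ergodic on $D_a$, whereas $\iota(G_0)$ is;*
4. *$j(g_id)=T_ij(d)$ for $i=1,2,3$.*

*Proof.* The group $\mathrm{PGL}_2(\mathbb Z)$ is non-elementary hyperbolic and has no nontrivial finite normal subgroup. It therefore contains an almost malnormal free subgroup $\langle u,v\rangle$ of rank two [DGO, Theorem 6.14 and Proposition 4.33].

Let this subgroup act on $\mathbb Z\sqcup\{\infty\}$: $u$ shifts $\mathbb Z$ and fixes $\infty$, and $v$ is the transposition of $0$ and $\infty$. Let $L$ be the stabilizer of $\infty$. The Schreier graph shows that $L$ has an infinite free basis containing $u$. Write it as $u,\ell_1,\ell_2,\ell_3,e_1,e_2,\dots$. By almost malnormality and the choice of the action, $\{L\}$ is the only finite $u$-orbit in $\mathrm{PGL}_2(\mathbb Z)/L$.

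Let $\mathbf e=(1,0,0)^{\mathsf T}$. The stabilizer in $G$ of the line $\mathbb Q\mathbf e$ acts on the lines of $\mathbb Q^3/\mathbb Q\mathbf e$. This gives a surjection π from that stabilizer onto $\mathrm{PGL}_2(\mathbb Z)$. Its kernel contains the maps
$$\mathbf x\mapsto\mathbf x+(mx_2+nx_3)\mathbf e,\qquad m,n\in\mathbb Z.$$
So $\ker\pi$ has infinite orbits on all lines other than $\mathbb Q\mathbf e$, and on all planes not containing $\mathbf e$. Put
$$\Lambda=\pi^{-1}(L),\qquad \Lambda_0=\pi^{-1}\langle u\rangle,\qquad G_0=\pi^{-1}\langle u,\ell_1,\ell_2\rangle .$$
Then $\{\Lambda\}$ is the only finite $\Lambda_0$-orbit in $G/\Lambda$.

Let Λ act on $Z\times\mathbb T^2$ through $L$, with $u$ acting trivially, $\ell_i$ by $\mathrm{id}\times T_i$, and $e_n$ by $a(e_n)\times\mathrm{id}$. Let $D_a$ be the coinduced action on $D=(Z\times\mathbb T^2)^{G/\Lambda}$. Let $j$ be the torus coordinate at the trivial coset, and let $g_i$ be a lift of $\ell_i$. This gives (4).

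Recall that a subgroup with only infinite orbits on an invariant set of coordinates is weakly mixing on the product of those coordinates. Also, every $g\ne1$ moves some coset, and the base is atomless, so the action is free. Together with (Q2), this gives (1).

The $\Lambda_0$-invariant functions are exactly the functions of the coordinate at the trivial coset. Hence the $G_0$-invariant functions form the copy of $L^\infty(Z)$ at that coordinate. Lifts of the $e_n$ act on this algebra by $a$. A conjugacy between $D_a$ and $D_b$ therefore restricts to one between $a$ and $b$. The converse is clear, so (2) holds.

This description also shows that $G_0$ is not ergodic. Finally, $G_0$ has no finite orbit on planes. For planes containing $\mathbf e$, this holds because $\pi(G_0)$ is nonamenable and stabilizers of points of $\mathbb P^1(\mathbb Q)$ are amenable. Thus $\iota(G_0)$ has no finite orbit on lines, and so none on $G/\Lambda$. This gives (3). ∎

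**Lemma 3.2.** *Let $H_1,H_2$ be measurable maps from $D_a$ to the free part of $D_b$, equivariant along endomorphisms $\delta_1,\delta_2$ of $G$. If $H_1(d)\in GH_2(d)$ almost everywhere, then $H_1=g_0H_2$ and $\delta_1=\mathrm{Ad}(g_0)\delta_2$ for a single $g_0\in G$.*

*Proof.* Write $H_1(d)=k(d)H_2(d)$. Then $k(gd)=\delta_1(g)k(d)\delta_2(g)^{-1}$. The set $\{(d,d'):k(d)=k(d')\}$ is invariant and non-null, hence conull by weak mixing. ∎

## 4. The construction

For Theorem B, replace $R$ by its Bernoulli extension. For Theorem A, let $R$ be the orbit relation of $\Gamma\curvearrowright[0,1]^\Gamma$. By (Q1), in both cases $R$ is a relation on a space $(X,\mu)$ that contains a free ergodic action of $\mathbb F_2=\langle s_1,s_2\rangle$. The edges $(z,s_iz)$ make each $R$-class a disjoint union of 4-regular trees. Fix a countable group $\Phi\le[R]$ generating $R$.

Put a probability measure of full support on $\Sigma=G\sqcup\{*\}$ that gives mass $1/2$ to $*$ and mass $2/5$ to $1\in G$. Let $(\Omega,R_\Omega)$ be the Bernoulli extension of $R$ with base $\Sigma^2$. A point of Ω is a root $x\in X$ together with independent Σ-labels on the edges of $[x]_R$.

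Call an edge *open* if its label lies in $G$, and *neutral* if its label is $1$. We use the following objects.

* $E\subset R_\Omega$ is the relation of being joined by an open path. Its classes are the *clusters*.
* $c:E\to G$ is the cocycle for which $c(s_iz,z)$ is the label of the open edge $(z,s_iz)$.
* $K\subset E$ is the relation of being joined by a neutral path.
* $U\subset\Omega$ is the event that the root lies on a bi-infinite simple neutral path. The union of all such paths is the *backbone*.

Since $3\cdot\frac25>1$, the event $U$ has positive conditional probability given $x$, and this probability does not depend on $x$.

Almost every infinite cluster meets $U$. Indeed, a cluster is a branching process whose generation sizes tend to infinity on survival. Each vertex of a generation has, independently, a fixed positive probability of starting two edge-disjoint neutral rays among its descendants.

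**Definition.** Let $R_a$, on the space $(Y,\nu)$, be the extension of $R_\Omega$ coinduced from $E$, $c$ and $D_a$. For $y\in Y$, write $x(y)\in X$ and $\omega(y)\in\Omega$ for its images, and $f(y)\in D$ for the $D$-label of the root.

The variable $f$ has law ρ and is independent of ω. It satisfies $f(y)=c(y,z)f(z)$ on $E$, and in particular it is $K$-invariant.

On the fixed space $Y=\Omega\times D^{\mathbb N}$, the lift of an element of $[R]$ permutes the coordinates and applies elements of $G$ to them. The permutation and the group elements depend only on ω. So the lift depends continuously on $a$, and $a\mapsto R_a$ is Borel. A conjugacy $D_a\to D_b$, applied to all labels, is an isomorphism $R_a\to R_b$ over $R$.

Let $\tau(z,z')$ be the probability that $z,z'\in[x]_R$ lie in the same cluster. It equals $2^{-n}$ if they are at distance $n$ in one tree, and $0$ if they lie in different trees. Hence
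$$\sum_{z'}\tau(z,z')^2=1+\sum_{n\ge1}4\cdot3^{n-1}4^{-n}=5. \tag{4.1}$$

**Lemma 4.1 (almost malnormality).** *For $\varphi,\psi,\varphi',\psi'\in\Phi$, the set*
$$\{(\omega,\omega')\in R_\Omega:\ \varphi\omega\,E\,\varphi'\omega',\ \ \psi\omega\,E\,\psi'\omega',\ \ (\varphi\omega,\psi\omega)\notin E\}$$
*has measure at most 5. In particular, almost all of its sections are finite.*

*Proof.* Fix the roots $x,x'$. The event requires two prescribed paths to be disjoint and open. Its probability is therefore at most $\tau(\varphi x,\varphi'x')\,\tau(\psi x,\psi'x')$. Sum over $x'$ using Cauchy–Schwarz and (4.1), and integrate over $x$. ∎

Say that transformations $\gamma_n$ preserving a σ-algebra $\mathcal G$ are *mixing over* $\mathcal G$ if, for all bounded $\xi,\xi'$,
$$\mathbb E(\xi\cdot\xi'\circ\gamma_n\mid\mathcal G)-\mathbb E(\xi\mid\mathcal G)\cdot\mathbb E(\xi'\mid\mathcal G)\circ\gamma_n\to0\quad\text{in }L^1 .$$
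This property is transitive in towers and can be checked on an $L^2$-dense set of bounded functions.

**Lemma 4.2.** *The relation $R_a$ is ergodic. In the setting of Theorem A, the lifted action $\sigma_a$ of Γ on $Y$ is free and mixing.*

*Proof.* Let $\gamma_n\in[R]$ be such that, almost surely, $\gamma_nx$ eventually leaves every finite subset of $[x]_R$.

Let $\xi,\xi'$ depend only on ω and the $D$-labels on $Fx$, where $F\subset\Phi$ is finite. Given ω, the functions $\xi$ and $\xi'\circ\gamma_n$ are independent unless some cluster meets both $Fx$ and $F\gamma_nx$. By (4.1), the probability of this event tends to zero. So $(\gamma_n)$ is mixing on $Y$ over Ω.

It is also mixing on Ω over $X$, because $Fx$ and $F\gamma_nx$ are eventually disjoint.

Taking $\gamma_n=s_1^n$ shows that invariant functions on $Y$ come from $X$, so $R_a$ is ergodic. Taking $\gamma_n\to\infty$ in Γ gives mixing, since the Bernoulli shift is mixing. Freeness passes to extensions. ∎

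The next lemma is a form of the indistinguishability of infinite clusters [LS].

**Lemma 4.3.** *Let $\approx$ be a Borel equivalence relation on a standard Borel space $V$. Let $h:U\subset Y\to V$ and $h_k:X\times D\to V$, for $k\in\mathbb N$, be measurable. Suppose that*
$$h(y)\in\{h_k(x(y),f(y)):k\in\mathbb N\},\qquad h(y)\approx h(z)\ \text{ for }(y,z)\in K|U .$$
*Then there is a measurable $H:X\times D\to V$ such that $h(y)\approx H(x(y),f(y))$, and $H(\gamma x,d)\approx H(x,d)$ for all $\gamma\in\mathbb F_2$.*

*If moreover $h(y)\approx h(z)$ on $E|U$, then $H(\gamma x,gd)\approx H(x,d)$ for all $(\gamma,g)\in\mathbb F_2\times G$.*

*Proof.* Write $x=x(y)$ and $d=f(y)$. Let $N(y)$ be the least $k$ with $h(y)\approx h_k(x,d)$. We show that $N$ is a function of $(x,d)$.

*Step 1.* Let $\mathcal G$ be the σ-algebra on $U$ generated by $x$, $d$ and the edge labels of the tree $\mathbb F_2x$. Choose an aperiodic $\beta\in[K|U]$ that is defined in terms of $x$ and these edge labels. It preserves $\mathcal G$.

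We claim that $(\beta^n)$ is mixing over $\mathcal G$. Let $F\subset\Phi$ be finite. By Lemma 4.1, there are only finitely many $n$ for which a cluster other than that of $y$ meets both $Fy$ and $F\beta^ny$. This gives mixing over $(\omega,d)$. The edge labels outside $\mathbb F_2x$ are independent given $\mathcal G$, and $Fy\cap F\beta^ny$ is eventually empty. This gives mixing of $(\omega,d)$ over $\mathcal G$, and proves the claim.

Since $h(y)\approx h(\beta^ny)$, the value $N(y)$ is determined by $N(\beta^ny)$ and $\mathcal G$. By the claim, $N$ and $N\circ\beta^n$ are asymptotically independent given $\mathcal G$. Letting $n\to\infty$ yields $\max_k\mathbb P(N=k\mid\mathcal G)=1$. Thus $N$ is $\mathcal G$-measurable.

*Step 2.* Fix $\varepsilon>0$. Choose $r$ and a function $N_r$ of $(x,d)$ and the edge labels in the $r$-ball of the tree around $x$, such that $\nu(U\cap\{N\ne N_r\})<\varepsilon$.

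For $s\in\{s_1^{\pm1},s_2^{\pm1}\}$, let $U_s$ be the event that the edge $\{x,sx\}$ belongs to the backbone. Given $(x,d)$ and $U_s$, the labels of the two half-trees on either side of this edge are independent. In each half-tree, run a non-backtracking random walk on the backbone for $r+1$ steps, starting away from the edge. Call the endpoints $y^+$ and $y^-$.

On a tree without leaves, the non-backtracking walk is doubly stochastic on oriented edges. By mass transport it preserves the measure $\bigsqcup_s\nu|U_s$ on oriented backbone edges. Hence the laws of $y^\pm$ are dominated by $4\nu$.

Let $N^\pm$ be the least $k$ with $h_k(x,d)\approx h_{N_r(y^\pm)}(x(y^\pm),d)$, or $\infty$ if there is none. Given $(x,d)$ and $U_s$, the variables $N^+$ and $N^-$ are independent. Both equal $N(y)$ outside a set of measure $8\varepsilon$. Two independent discrete variables agree with probability at most the largest atom of either. Letting $\varepsilon\to0$, we see that $N$ is a function of $(x,d)$ on $U_s$.

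The four sets $U_s$ cover $U$, and their intersection has positive conditional probability given $(x,d)$. So $N=N(x,d)$ on $U$. Put $H=h_N$.

*Step 3.* Let $g\in G$ and $i\in\{1,2\}$. With positive conditional probability given $(x,d)$, both $y$ and $s_iy$ lie in $U$ and the edge between them has label $g$. Taking $g=1$ gives $H(s_ix,d)\approx H(x,d)$. Under the stronger hypothesis we get $H(s_ix,gd)\approx H(x,d)$ for all $g$, and the pairs $(s_i,g)$ generate $\mathbb F_2\times G$. ∎

**Corollary 4.4.**

1. *$E|U$ is ergodic on $U\subset Y$, and $K|U$ is ergodic on $U\subset\Omega$.*
2. *$K|U$ is nowhere amenable on $U\subset Y$.*
3. *For each $g\in G$ there is $\beta_g\in[E|U]$ with $c(\beta_gy,y)=g$ for all $y\in U$.*

*Proof.* For (1), apply Lemma 4.3 to indicator functions. Use that $\mathbb F_2\curvearrowright X$ and $G\curvearrowright D$ are ergodic and that $f$ is independent of ω.

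For (2), note that the backbone is a treeing of $K|U$ without leaves. By (1), almost every component has a vertex of degree at least three, and hence at least three ends. In an amenable treed pmp relation, almost every component has at most two ends [Ad].

For (3), work in Ω. For some $n$, there is a set $C\subset U$ of relative measure $1/n$ such that $s_1C\subset U$ and the $s_1$-edge at each point of $C$ has label $g$. Divide $U$ into sets $C_1,\dots,C_n$ of equal measure. Define $\beta_g$ on $C_l$ as a composition $C_l\to C\xrightarrow{s_1}s_1C\to C_l$. By (1), the outer maps can be chosen to be partial isomorphisms of $K$. ∎

It remains to prove that stable isomorphism of $L(R_a)$ and $L(R_b)$ implies that $a$ and $b$ are conjugate.

## 5. Spectral gap for coinduced extensions

We will apply this section twice, so we work with a general coinduced extension $\mathcal Y\to\mathcal X$ as in §2. Put $M=L(\mathcal R_{\mathcal Y})$ and $A=L^\infty(\mathcal Y)$. Fix a countable group $\Psi\le[\mathcal R]$ generating $\mathcal R$.

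Call a subrelation $S\subset\mathcal R_{\mathcal Y}$ *admissible* if, for all $\varphi,\psi\in\Psi$, the relation
$$\{(y,z)\in S:\ \varphi y\,\mathcal E\,\varphi z,\ \ \psi y\,\mathcal E\,\psi z,\ \ (\varphi y,\psi y)\notin\mathcal E\}$$
has finite classes. By Lemma 4.1, the whole relation $R_a$ is admissible for $Y\to\Omega$.

The space $L^2(M)$ is a direct integral over $\mathcal R$. Its fibres are tensor products of copies of $L^2(V)=\mathbb C\oplus L^2_0(V)$, one for each $\mathcal E$-class. Write $w=\sum_nw_n$, where $w_n$ is the component with exactly $n$ factors in $L^2_0(V)$. We call $n$ the *degree*.

Let $\tilde V=V\times V\times[0,1)$, with the group acting diagonally on $V\times V$ and trivially on $[0,1)$. Let $\tilde{\mathcal Y}$ be the corresponding coinduced extension, and let $\tilde M$ be its von Neumann algebra. The first coordinate $\tilde V\to V$ gives an inclusion $M\subset\tilde M$. We call the other two coordinates the *new variables*.

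For $0\le t<1$, define a measure-preserving map of $\tilde V$ by
$$(v,v',s)\mapsto\begin{cases}(v,v',s+t)&\text{if }s+t<1,\\ (v',v,s+t-1)&\text{otherwise.}\end{cases}$$
It commutes with the group action. Applying it to all labels gives trace-preserving automorphisms $\alpha_t$ of $\tilde M$. They converge pointwise to the identity in $\|\cdot\|_2$ as $t\to0$.

Let $\mathcal K\subset L^2(\tilde M)$ be the $M$-subbimodule of degree at least two in the new variables, and let $P_{\mathcal K}$ be the projection onto it. For $\xi\in L^2_0(V)$ we have $\alpha_t\xi=(1-t)\xi+\xi^\perp$, where $\xi^\perp$ has mean zero in the new variables. Taking tensor products gives, for $w\in M$,
$$\mathbb E_M\alpha_t(w)=\sum_n(1-t)^nw_n, \tag{5.1}$$
$$\|P_{\mathcal K}\alpha_t(w)\|_2^2=\sum_n\mathbb P\big(\mathrm{Bin}(n,1-(1-t)^2)\ge2\big)\,\|w_n\|_2^2. \tag{5.2}$$
From (5.1),
$$\|\alpha_t(w)-w\|_2^2=2\sum_n\big(1-(1-t)^n\big)\|w_n\|_2^2\le2\|\alpha_t(w)-\mathbb E_M\alpha_t(w)\|_2^2. \tag{5.3}$$

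**Proposition 5.1.** *Let $S$ be admissible, let $p\in A$ be a projection, and let $T\subset pL(S)p$ have no amenable direct summand. Then $\sum_{k\ge n}\|w_k\|_2^2\to0$ as $n\to\infty$, uniformly on the unit ball of $T'\cap pMp$. Consequently $\alpha_t\to\mathrm{id}$ uniformly on that ball.*

*Proof.* Consider pairs $(y,J)$, where $J$ is a finite set of at least two $\mathcal E$-classes inside the class of $y$. Put $(y,J)\sim(z,J)$ when $y\,S\,z$.

For a tuple $(\varphi_1,\dots,\varphi_k)$ in Ψ, consider the pairs $(y,J)$ for which $\varphi_1y,\dots,\varphi_ky$ list the classes in $J$ without repetition. These countably many sets cover all pairs. By admissibility, each of them meets each ∼-class in a finite set. Hence ∼ has a measurable selector: there is $r(y,J)\in[y]_S$ depending only on the ∼-class of $(y,J)$.

The bimodule $\mathcal K$ is the direct integral, over $(y,y')\in\mathcal R_{\mathcal Y}$, of the spaces $\bigoplus_{|J|\ge2}\mathcal H_J$. Here $\mathcal H_J$ is the tensor product, over the classes in $J$, of the mean-zero functions of their new variables. Put $\mathcal L_z=\bigoplus_{J:\,r(z,J)=z}\mathcal H_J$. Then
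$$\bigoplus_{|J|\ge2}\mathcal H_J=\bigoplus_{z\in[y]_S}\mathcal L_z .$$
Embed the spaces $\mathcal L_z$ measurably in $\ell^2$. This embeds $\mathcal K$, as an $L(S)$–$M$-bimodule, in
$$L^2\big(\{(y,z,y'):y\,S\,z,\ z\,\mathcal R_{\mathcal Y}\,y'\}\big)\otimes\ell^2=\big(L^2(L(S))\otimes_AL^2(M)\big)\otimes\ell^2 .$$
Since $A$ is amenable, the $T$-bimodule $p\mathcal Kp$ is weakly contained in the coarse one.

Let $t_n\to0$, and let $w^{(n)}$ lie in the unit ball of $T'\cap pMp$. The contractions $p\alpha_{t_n}(w^{(n)})p$ asymptotically commute with $T$, so their images under $P_{\mathcal K}$ satisfy the hypotheses of (Q6). Therefore
$$\lim_{t\to0}\ \sup_w\|P_{\mathcal K}\alpha_t(w)\|_2=0,$$
where the supremum is over that unit ball. For fixed $t>0$, the coefficients in (5.2) tend to 1 as $n\to\infty$. This proves the first assertion. The second follows from the equality in (5.3). ∎

**Proposition 5.2.** *Let $S$ be admissible, let $W\subset\mathcal Y$ be non-null, and let $S_0\subset S|W$ be nowhere amenable. Let $h$ be an $S_0$-invariant measurable map from $W$ to a standard Borel space. Then, on some non-null subset of $W$, the map $h$ agrees with a function of the point of $\mathcal X$ and finitely many coordinates of $V^{\mathbb N}$.*

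*Proof.* For $I\subset\mathbb N$, let $\mathbb E^I$ integrate out the coordinates in $I$. For a finite Borel partition $\mathcal P$ of the target, put
$$q_{\mathcal P}(I)=\sum_{C\in\mathcal P}\|\mathbb E^I1_{h^{-1}(C)}\|_2^2 .$$
Let $y^I$ be obtained from $y$ by resampling the coordinates in $I$. Then $q_{\mathcal P}(I)$ is the probability that $y,y^I\in W$ and that $h(y),h(y^I)$ lie in the same cell. Along a refining sequence of partitions that separates points, it decreases to
$$q(I)=\mathbb P\big(y,y^I\in W,\ h(y)=h(y^I)\big).$$

Suppose that $q([k,\infty))>0$ for some $k$. Then, with positive probability, the conditional law of $h$ given $\mathcal X$ and the coordinates below $k$ has an atom. A measurable choice of atom is the required function.

Suppose instead that all these numbers vanish. We have $q_{\mathcal P}([k,l])\to q_{\mathcal P}([k,\infty))$ as $l\to\infty$. So for any $n$ and $\varepsilon>0$ there are disjoint finite intervals $I_1,\dots,I_n$ and a single partition $\mathcal P$ with $\sum_iq_{\mathcal P}(I_i)<\varepsilon$.

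Averaging over random signs gives a function $u=\sum_C\pm1_{h^{-1}(C)}$ with $\sum_i\|\mathbb E^{I_i}u\|_2^2<\varepsilon$. A set of fewer than $n$ coordinates misses some $I_i$, so $\sum_{k<n}\|u_k\|_2^2<\varepsilon$. But $|u|=1_W$, and $u$ commutes with $L(S_0)$. For large $n$ and small $\varepsilon$, this contradicts Proposition 5.1. ∎

## 6. From factors to equivalence relations

We return to the construction of §4. Objects attached to $b$ carry the subscript $b$, and objects attached to $a$ usually carry none. Put
$$M=L(R_a),\qquad A=L^\infty(Y),\qquad Q=L(E).$$
Thus $A\subset Q\subset A\rtimes\mathbb F_2\subset M$. Let $\tilde M$ and $\alpha_t$ be as in §5 for the extension $Y\to\Omega$.

**Lemma 6.1.**

1. *If $P\subset pMp$ and $P\not\prec_MQ$, then $P'\cap p\tilde Mp\subset M$.*
2. *If $P\subset qQq$ and $P\not\prec_QA$, then $P'\cap qMq\subset Q$.*

*Proof.* In each case take unitaries $u_n\in P$ as in (Q4). It suffices to show that $\langle u_n\xi u_n^*,\xi'\rangle\to0$ for $\xi,\xi'$ in a total subset of $L^2(\tilde M)\ominus L^2(M)$, respectively of $L^2(M)\ominus L^2(Q)$.

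(1) As a right $M$-module, the first space is generated by bounded functions ξ on $\tilde Y$ of the following kind. They satisfy $\mathbb E(\xi\mid Y)=0$, and they depend only on $y$ and the new variables at $Fy$, for some finite $F\subset\Phi$.

For two such functions, the kernel of $\mathbb E_M(\xi'^*u_n\xi)$ is bounded by a constant times $|u_n(y,z)|$. By independence, it vanishes unless $\varphi y\,E\,\psi z$ for some $\varphi,\psi\in F$. Writing $v_\varphi\in M$ for the unitary implementing φ, we obtain
$$\|\mathbb E_M(\xi'^*u_n\xi)\|_2\le\mathrm{const}\cdot\sum_{\varphi,\psi\in F}\|\mathbb E_Q(v_\varphi u_nv_\psi^*)\|_2\to0 .$$

(2) As a right $Q$-module, the second space is generated by the elements $w_\varphi=v_\varphi1_{\{y:(\varphi y,y)\notin E\}}$. By Lemma 4.1, $\|\mathbb E_Q(w_\psi^*u_nw_\varphi)\|_2^2$ is the integral of $|u_n|^2$ over a fixed subset of $E$ of finite measure. The kernels $u_n$ are bounded by 1. By their choice, they tend to zero in measure on every such subset. So the integral tends to zero. ∎

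**Proposition 6.2.** *If $L(R_a)$ and $L(R_b)$ are stably isomorphic, then $R_a$ and $R_b$ are stably isomorphic.*

*Proof.* Both algebras are II₁ factors. After cutting down and conjugating, we have an isomorphism $\theta:p_bM_bp_b\to pMp$, where $p\in A$ and $p_b=1_{W_b}$ with $W_b\subset U_b$. Put
$$B=\theta(A_bp_b),\qquad P=\theta\big(\{(\xi\circ f_b)p_b:\xi\in L^\infty(D)\}\big),\qquad T=P'\cap pMp .$$

The algebra $\theta^{-1}(T)$ is the algebra of the subrelation $\{f_b(y)=f_b(z)\}$ of $R_b|W_b$. This subrelation contains $K_b|W_b$. It is contained in $E_b$, because labels of distinct clusters are independent and ρ is atomless. Hence $T$ has no amenable direct summand, $B$ is a Cartan subalgebra of $T$, and $\theta^{-1}(T)\subset A_b\rtimes\mathbb F_2$.

By Proposition 5.1, $\alpha_t\to\mathrm{id}$ uniformly on the unit ball of $P$.

*Claim: $P\prec_MQ$.* Suppose not. Then $P'\cap p\tilde Mp\subset M$ by Lemma 6.1(1). Let $P\subset P_1\subset pMp$ be any subalgebra on whose unit ball the convergence is uniform. We show that it is also uniform on the unit ball of the algebra $P_2$ generated by the normalizer of $P_1$.

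Let $z_t$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{u\alpha_t(u^*):u\in\mathcal U(P_1)\}$. It is a contraction, $uz_t=z_t\alpha_t(u)$ for $u\in P_1$, and $\|z_t-p\|_2\to0$.

If a unitary $w$ normalizes $P_1$, then $w^*z_t\alpha_t(w)z_t^*$ commutes with $P_1$, and so lies in $M$. By linearity and weak continuity, $z_t\alpha_t(w)z_t^*\in M$ for all $w\in P_2$. For contractions $w\in P_2$ this gives
$$\|\alpha_t(w)-\mathbb E_M\alpha_t(w)\|_2\le2\|z_t-\alpha_t(p)\|_2 .$$
The right side tends to zero, and (5.3) gives uniform convergence on the unit ball of $P_2$.

Apply this first to $P_1=P$, for which $P_2\supset B$, and then to $P_1=B$. We get uniform convergence on the unit ball of $pMp$. However, $A$ contains a unitary $u$ of any pure degree $n$: take a product of mean-zero signs of $n$ distinct coordinates. By (5.1),
$$\|\mathbb E_M\alpha_t(pu)\|_2\le\|\alpha_t(p)-p\|_2+(1-t)^n .$$
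Since $\|pu\|_2=\|p\|_2$, this contradicts uniform convergence. The claim follows.

We now distinguish two cases. In both, we use that every projection of a finite von Neumann algebra is unitarily conjugate to a projection in any given maximal abelian subalgebra.

*Case 1: $P\not\prec_MA$.* Take $\phi:Pp_0\to qQq$ and $v$ as in (Q4), with $q$ the support of $\mathbb E_Q(v^*v)$. Then $\phi(Pp_0)\not\prec_QA$, since otherwise composing the intertwiners would give $P\prec_MA$. By Lemma 6.1(2), $v^*Tv\subset Q$.

We have $vv^*\in T$. Multiplying $v$ on the left by a unitary of $T$, we may assume that $vv^*\in B$. Then $v^*Bv$ is a Cartan subalgebra of the nonamenable algebra $v^*Tv\subset A\rtimes\mathbb F_2$. By (Q5), $B\prec_MA$.

*Case 2: $P\prec_MA$.* Take $\phi:Pp_0\to Aq$ and $v$ as in (Q4). The algebra $N=\phi(Pp_0)'\cap qMq$ is the algebra of a subrelation, so it has $Aq$ as a Cartan subalgebra. It also contains $v^*v$.

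Multiplying $v$ on the right by a unitary of $N$, we may assume that $v^*v\in A$. Then $vAv^*$ is a Cartan subalgebra of $vNv^*=vv^*Tvv^*$, which is nonamenable. Applying (Q5) in $A_b\rtimes\mathbb F_2$ gives $A\prec_MB$.

In either case, (Q4) shows that $Ap$ and $B$ are unitarily conjugate in $pMp$. So $R_a$ and $R_b$ have isomorphic restrictions. ∎

## 7. From equivalence relations to conjugacy

### 7.1. The choice of ζ

The relation $R_\Omega$ depends on neither ζ nor $a$. Let $\hat\Omega=\Omega\times G$, with counting measure on $G$, and let $\hat R=R_\Omega\times(G\times G)$.

Call ζ *bad* if there are

* an absolutely continuous probability measure $m$ on $\hat\Omega$,
* probability measures $m_1,m_2,m_3$ on $\hat R$ with both marginals equal to $m$, and
* a measurable map $k:\hat\Omega\to\mathbb T^2$,

such that $k(z')=T_ik(z)$ for $m_i$-almost every $(z,z')$, for $i=1,2,3$.

**Lemma 7.1.** *Only countably many ζ are bad.*

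*Proof.* The measures $m_i$ are absolutely continuous with respect to the canonical σ-finite measure on $\hat R$. So the witnesses $(m,m_1,m_2,m_3,k)$ lie in a separable metrizable space, where we use total variation for the measures and local convergence in measure for $k$.

Suppose that uncountably many points are bad. Then there are a bad ζ and bad $\zeta_n\ne\zeta$ whose witnesses converge to a witness $(m,m_1,m_2,m_3,k)$ for ζ. Let $k_n$ be their maps, put $\Delta_n=k_n-k$, and let $\lambda_n=(\Delta_n)_*m$. Then $\lambda_n$ converges weakly to the point mass at $0$. With $m_i$-probability tending to one,
$$\Delta_n(z')=T_i\Delta_n(z)\quad(i=1,2),\qquad \Delta_n(z')=\Delta_n(z)+\zeta_n-\zeta\quad(i=3).$$

In particular $\|(T_i)_*\lambda_n-\lambda_n\|\to0$ for $i=1,2$. This forces $\lambda_n(\{0\})\to1$. Otherwise, along a subsequence, we could normalize the restrictions of $\lambda_n$ to a small punctured neighbourhood of $0$ and project them to $\mathbb P^1(\mathbb R)$. A limit would be an $\mathrm{SL}_2(\mathbb Z)$-invariant probability measure on $\mathbb P^1(\mathbb R)$, and there is none.

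Thus $\Delta_n(z)=\Delta_n(z')=0$ with $m_3$-probability tending to one. Hence $\zeta_n=\zeta$ for large $n$, a contradiction. ∎

**From now on, fix a ζ that is not bad.**

Suppose that $\Theta:R_a|W\to R_b|W_b$ is an isomorphism between restrictions to non-null sets. By ergodicity we may arrange that $W_b\subset U_b$. To *shrink* will mean to replace $W$ by a non-null subset and $W_b$ by its image.

**Lemma 7.2.** *The map $f_b\circ\Theta$ does not agree with a function of $\omega(y)$ on any non-null subset of $W$.*

*Proof.* Otherwise, after shrinking, $f_b(\Theta y)=F(\omega(y))$ on $W$. By Corollary 4.4(1), there is a measurable $r:U_b\to W_b$ with $r(y)\,E_b\,y$. Define $\chi:U_b\to\hat\Omega$ and $k:\hat\Omega\to\mathbb T^2$ by
$$\chi(y)=\big(\omega(\Theta^{-1}r(y)),\ c(y,r(y))\big),\qquad k(\omega,g)=j(gF(\omega)).$$
Then $k\circ\chi=j\circ f_b$.

Give $U_b$ its normalized measure. Let $m$ be the law of χ, which is absolutely continuous. Let $m_i$ be the law of $(\chi,\chi\circ\beta_{g_i})$, with $\beta_{g_i}$ as in Corollary 4.4(3). By Lemma 3.1(4), these data show that ζ is bad. ∎

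### 7.2. Recovering the clusters

**Lemma 7.3.** *After shrinking, there is $\varphi\in\Phi$ with $\varphi W\subset U$ such that, for $y,z\in W$:*

1. *$\Theta y\,E_b\,\Theta z$ implies $\varphi y\,E\,\varphi z$;*
2. *$f_b(\Theta y)$ is a function of $(x(\varphi y),f(\varphi y))$.*

*Proof.* Put $h=f_b\circ\Theta$. Let $K^*\subset E^*$ be the pullbacks to $W$ of $K_b|W_b\subset E_b|W_b$. Then $K^*$ is nowhere amenable, $h$ is $K^*$-invariant, and $h(y)\in Gh(z)$ on $E^*$.

Apply Proposition 5.2 with $S=R_a$. After shrinking, $h$ agrees on $W$ with a function of the form
$$\tilde F(y)=F\big(\omega(y),f(\varphi_1y),\dots,f(\varphi_ky)\big),\qquad\varphi_i\in\Phi .$$
Choose $k$ as small as possible, over all shrinkings and all such representations. By Lemma 7.2, $k\ge1$. Labels in one cluster determine each other given ω, so by minimality the clusters of $\varphi_1y,\dots,\varphi_ky$ are distinct. Let $J(y)$ be the set of these $k$ clusters.

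*The map $J$ is $E^*$-invariant.* Otherwise there are $\psi\in\Phi$, $g\in G$ and a non-null set of $y\in W\cap\psi^{-1}W$ on which
$$\tilde F(y)=g\tilde F(\psi y),\qquad J(y)\ne J(\psi y).$$
We may assume that the pattern of coincidences among these $2k$ clusters is constant on this set. Condition on an ω with this pattern, and on the labels of the common clusters, of which there are fewer than $k$. Under this conditioning, the functions $\tilde F$ and $g\tilde F\circ\psi$ on $Y$ are independent.

Independent random variables almost surely agree only at atoms of their laws. The atoms can be enumerated by countably many measurable functions of the conditioning data. So on a non-null set, $h$ is a function of ω and fewer than $k$ labels. This contradicts minimality.

If $k\ge2$, the invariance of $J$ and Lemma 4.1 would make the classes of $E^*$ finite. So $k=1$. Put $\varphi=\varphi_1$; then (1) holds. The cluster of $\varphi y$ is infinite, so it meets $U$. After shrinking and moving $\varphi y$ within its cluster, we have $\varphi W\subset U$.

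To prove (2), replace Θ by $\Theta\varphi^{-1}$. Then $E^*\subset E$, and $h=F\circ\kappa$ for some $F$, where $\kappa(y)=(\omega(y),f(y))\in\Omega\times D$.

Let $R_D$ be the orbit relation of $D_a$. The product relation $R_\Omega\times R_D$ is a coinduced extension of $\mathcal R=R\times R_D$. The data are the subrelation $\mathcal E=(\text{equality on }X)\times R_D$, the trivial cocycle, and the base $\Sigma^2$. Consider the subrelation
$$S=\big\{\big((\omega',c(\omega',\omega)d),(\omega,d)\big):\omega'\,E\,\omega\big\}\subset R_\Omega\times R_D .$$
Two $S$-related points with the same $X$-coordinate are equal. So $S$ is admissible for the generating group $\Phi\times G$.

Let $\bar W\subset\Omega\times D$ be the set where the density of $\kappa_*(\nu|W)$ is positive. Let $S_0\subset S|\bar W$ consist of the pairs on which $F$ takes equal values. The map κ sends $K^*$ into $S_0$ and is injective on classes. If $S_0$ were hyperfinite on a non-null subset of $\bar W$, then $K^*$ would be hyperfinite on its non-null preimage in $W$. So $S_0$ is nowhere amenable.

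By Proposition 5.2, on a non-null subset of $\bar W$ the map $F$ is a function of $(x,d)$ and finitely many edge labels. Since Σ is countable, we can shrink so that those labels are constant. This proves (2). ∎

Replace Θ by $\Theta\varphi^{-1}$, so that $W\subset U$ and $\Theta^{-1}$ maps $E_b|W_b$ into $E$. Apply Lemma 7.3 to $\Theta^{-1}$, with $a$ and $b$ interchanged, to obtain $\varphi'\in\Phi$. For $y,z\in W_b$ we then have
$$y\,E_b\,z\ \Longrightarrow\ \Theta^{-1}y\,E\,\Theta^{-1}z\ \Longrightarrow\ \varphi'y\,E_b\,\varphi'z .$$
Since $E_b|W_b$ is aperiodic, Lemma 4.1 forces $\varphi'y\,E_b\,y$ on $W_b$. Shrink so that $c(\varphi'y,y)$ is constant. We have reached the following symmetric situation.

> **(∗)** $W\subset U$ and $W_b\subset U_b$, and Θ maps $E|W$ onto $E_b|W_b$. Moreover, $f_b(\Theta y)$ is a function of $(x(y),f(y))$, and $f(y)$ is a function of $(x(\Theta y),f_b(\Theta y))$.

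### 7.3. Recovering the action

**Lemma 7.4.** *Under (∗), there is a measure-preserving $G$-equivariant map $H_0:D_a\to D_b$ with $f_b(\Theta y)\in G\,H_0(f(y))$ for $y\in W$.*

*Proof.* Choose a measurable $r:U\to W$ with $r(y)\,E\,y$ and $r|W=\mathrm{id}$. Put $h=f_b\circ\Theta\circ r$. By (∗), for a fixed function $F$ we have
$$h(y)\in\{F(\gamma x(y),gf(y)):\gamma\in\mathbb F_2,\ g\in G\},$$
and $h(y)\in Gh(z)$ on $E|U$. Lemma 4.3, applied to the orbit relation of $D_b$, gives $H:X\times D_a\to D_b$ with
$$h(y)\in G\,H(x(y),f(y)),\qquad H(\gamma x,gd)\in G\,H(x,d). \tag{7.1}$$

The law of $h$ is absolutely continuous with respect to ρ. Since $U$ is independent of $(x,f)$, so is the law of $H$. In particular, $H$ takes values in the free part of $D_b$. These properties and (7.1) persist if $H$ is multiplied by a measurable $G$-valued function.

Write $H_x=H(x,\cdot)$. For almost every $x$, the equation $H_x(gd)=w_x(g,d)H_x(d)$ defines a cocycle $w_x$ of $D_a$ into $G$. By Lemma 3.1(1) and measurable selection, we can modify $H$ so that each $H_x$ is equivariant along an endomorphism $\delta_x$ of $G$.

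Suppose that $\delta_x$ has finite image for a non-null set of $x$. For those $x$, weak mixing makes $H_x$ constant. The set of $x$ for which $H_x$ takes values in a single orbit is $\mathbb F_2$-invariant by (7.1), hence conull. Then $f_b\circ\Theta$ is a function of $x(y)$ on a non-null subset of $W$. This contradicts Lemma 7.2.

By (Q3), we can therefore modify $H$ again so that $\delta_x\in\{\mathrm{id},\iota\}$. By (7.1) and Lemma 3.2, for each $\gamma\in\mathbb F_2$ and almost every $x$ there is $g_0\in G$ with
$$H_{\gamma x}=g_0H_x,\qquad \delta_{\gamma x}=\mathrm{Ad}(g_0)\delta_x .$$
Since ι is outer and the centre of $G$ is trivial, $g_0=1$. By ergodicity of $\mathbb F_2\curvearrowright X$, neither $H_x=H_0$ nor $\delta_x=\delta$ depends on $x$.

The measure $(H_0)_*\rho$ is invariant and absolutely continuous, so it equals ρ. If $\delta=\iota$, then $G_0\curvearrowright D_b$ would be a factor of $\iota(G_0)\curvearrowright D_a$, contrary to Lemma 3.1(3). So $\delta=\mathrm{id}$. ∎

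**Proof of Theorems A and B.** Suppose that $L(R_a)$ and $L(R_b)$ are stably isomorphic. By Proposition 6.2 and §7.2, there is an isomorphism Θ satisfying (∗).

Apply Lemma 7.4 to Θ and to $\Theta^{-1}$. We obtain equivariant measure-preserving maps $H_0:D_a\to D_b$ and $H_1:D_b\to D_a$ with
$$H_1H_0(f(y))\in Gf(y)\qquad\text{for }y\in W.$$
The set $\{d:H_1H_0(d)\in Gd\}$ is thus non-null. It is invariant, hence conull. By Lemma 3.2 and triviality of the centre, $H_1H_0=\mathrm{id}$. So $H_0$ is a conjugacy, and $a,b$ are conjugate by Lemma 3.1(2).

All other assertions of Theorem B were proved in §4. For Theorem A, the actions $\sigma_a$ are free and mixing by Lemma 4.2, and their crossed products are the factors $L(R_a)$. An isomorphism over $R$ is a conjugacy of the lifted Γ-actions. ∎

## 8. Proof of Corollary C

**(1)** Theorem A gives one reduction. Composing actions with a surjection $\mathbb F_\infty\to\Gamma$ gives the other.

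**(2)** Each of the five relations lies between conjugacy and stable von Neumann equivalence. So the map of Theorem A reduces $\mathsf C$ to each of them. Isomorphism of transformations reduces to $\mathsf C$, as noted in §1.

Graph isomorphism is complete analytic [FS], and it reduces to isomorphism of countably infinite torsion-free abelian groups [PS]. It remains to reduce the latter relation to $\mathsf C$.

Given such a group, let $C$ be its compact dual, and let $\mathrm{GL}_2(\mathbb Z)$ act on $C^2$ with Haar measure. This assignment is Borel: the action is the fixed action on $(\mathbb T^{\mathbb N})^2$, equipped with an atomless measure that depends in a Borel way on the group. Isomorphic groups give conjugate actions.

Conversely, by torsion-freeness and Fourier expansion, the functions invariant under $(x,y)\mapsto(x,x+y)$ are exactly the functions of $x$. Using the flip as well, any conjugacy has the form $\phi\times\phi$, where $\phi(x+y)=\phi(x)+\phi(y)$ almost everywhere. Hence φ agrees almost everywhere with an isomorphism of compact groups, and the original groups are isomorphic.

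**(3)** Let Γ be the extended mapping class group of the sphere with five punctures. By [CIK, Theorem 3.1] and (Q4), corners of its group measure space factors have a unique Cartan subalgebra up to unitary conjugacy. So stable von Neumann equivalence of its free ergodic actions implies stable orbit equivalence.

By [Ki], every measure equivalence coupling of Γ with itself has a $\Gamma\times\Gamma$-equivariant map to Γ. Apply this to the coupling given by a stable orbit equivalence. The preimage of the identity is a common fundamental domain, and both actions are conjugate to the diagonal action on it. So the five relations coincide for this Γ, and (1) applies.

**(4)** Such a group has a free ergodic pmp action, and its cocompact cross-section relation $R$ is ergodic and nonamenable [KPV, §4]. By [GL, §5.5], based on [BHI, Proposition 8.3], there is a Borel map from the ergodic extensions of $R$ to the free ergodic pmp actions of the group with two properties. Extensions isomorphic over $R$ go to conjugate actions. Stably von Neumann equivalent actions come only from extensions with stably isomorphic factors. Compose this map with the map of Theorem B. ∎
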